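\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{geometry}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\om}{\Omega}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\vp}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\title{Sharp integrability of second derivatives for linear elliptic equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet problem
$$
-\sum_{i,j=1}^n a^{ij}D_{ij}u=f \;\;\text{ in $\om$}\quad\text{and}\quad u=0\;\;\text{ on $\partial\om$}
$$
in dimensions $n\ge3$, where the symmetric matrix $A=[a^{ij}]$ is only measurable and has its eigenvalues in $[1,K]$. We find the exact range of $p$ for which $D^2u$ satisfies an interior $L^p$-estimate. This is done in dimension three for every $K>4$ (the Cordes condition covers $K<4$), and in all dimensions for every $K$ above an absolute constant. In dimension three the critical exponent is the root of an explicit equation. It decreases from $2$ to $0$ and is asymptotic to $48/K^2$. As a consequence, the three-dimensional problem has a continuous strong solution in $W^{2,1}_{loc}(\om)$ for all such $A$ and all $f\in L^3(\om)$ if and only if $K<5.346\ldots$.
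\end{abstract}

\section{Introduction}

Let $\om\subset\rn$ be a bounded domain, $n\ge3$. This paper is about the Dirichlet problem
\begin{equation}\label{DP}
\left\{
\begin{aligned}
Lu:=-\sum_{i,j=1}^n a^{ij}D_{ij}u&=f\quad\text{in $\om$},\\
u&=0\quad\text{on $\partial\om$}.
\end{aligned}
\right.
\end{equation}
We fix a number $K>1$ and impose two conditions on $A=[a^{ij}]$:
\begin{enumerate}
\item[(A1)] $A$ is a measurable function with values in the symmetric matrices.
\item[(A2)] $|\xi|^2\le A(x)\xi\cdot\xi\le K|\xi|^2$ for all $x\in\om$ and $\xi\in\rn$.
\end{enumerate}

When $A$ has vanishing mean oscillation and $\om$ is smooth, \eqref{DP} is well posed in $W^{2,p}(\om)$ for $1<p<\infty$; see \cite{CFL}, and \cite{Kr} for critical lower order terms. Kim and Oh \cite{KO} reached the endpoint $f\in L^1(\om)$. They obtained a unique solution with gradient in $L^{\frac n{n-1},\infty}$, assuming also that $\operatorname{div}A\in L^{n,1}$. These results lead to the question of how much integrability of $Du$ and $D^2u$ comes from ellipticity alone. More precisely, we ask for which $p>0$ the estimate
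\begin{equation}\label{est}
\|D^2u\|_{L^p(B_{1/2})}\le C\left(\|u\|_{L^\infty(B_1)}+\|Lu\|_{L^n(B_1)}\right),\qquad u\in W^{2,n}(B_1),
\end{equation}
holds with $C=C(n,K,p)$ for all $A$ satisfying (A1) and (A2).

In the plane, Astala's theorem \cite{As} gives the range $p<2K/(K-1)$ for solutions of $Lu=0$, and this is optimal \cite{AFS}; see also \cite{MTY} for recent planar Hessian estimates. For $n\ge3$, the theory of Cordes and Talenti \cite{Co,Ta} gives $p=2$ when $K$ is small enough, which for $n=3$ means $K<4$. Examples of Ural'tseva \cite{Ur} and Safonov \cite{Sa} show that some such restriction is needed. For arbitrary $K$, Lin \cite{Lin} proved \eqref{est} with a small exponent $p>0$, following a gradient estimate of Evans \cite{Ev}. The size of this exponent has been studied mainly for supersolutions \cite{ASS,Le,Mo,NT}. Mooney \cite{Mo} obtained a lower bound of order $K^{1-n}$, and an example in \cite{ASS} shows that the exponent for supersolutions is always less than $1$. On the negative side, Le, Sun, and Tran \cite{LST} recently showed that for $n=3$ and $K=2^{81}$ even the $L^1$-norm of $Du$ is not controlled. The optimal exponent on the \emph{right-hand} side of the maximum principle, conjectured by Pucci, has also just been found \cite{CTW,HW}. To our knowledge, the optimal exponent in \eqref{est} was not known for any $K$ beyond the Cordes range.

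\medskip

Our first aim is to bound this exponent from both sides. For a symmetric matrix $X$ with eigenvalues $\lambda_1,\dots,\lambda_n$, put
$$
P(X)=\prod_{i=1}^n(1+\lambda_i)_+,\qquad \phi(X)=2-P(X)-P(-X),
$$
and
\begin{equation}\label{defG}
G_p(X)=\int_0^\infty\phi(sX)\,s^{-p-1}\,ds\qquad(0<p<2).
\end{equation}
For $1\le j\le n-1$, let $X_j$ be the diagonal matrix with $j$ entries equal to $-1$ and $n-j$ entries equal to $r_j=Kj/(n-j)$. The number $G_p(X_j)$ is given by the finite sum \eqref{formula} below, and it tends to $+\infty$ as $p\to0$. Let $p_j$ be the smallest zero of $p\mapsto G_p(X_j)$ in $(0,2)$, with $p_j=2$ if there is none. We define
$$
p_-=\min_{1\le j\le n-1}p_j\qquad\text{and}\qquad p_+=\min\left\{p_j:\frac{n}{K+1}<j<\frac n2\right\},
$$
with $p_+=2$ if the second set is empty.

\begin{thm}\label{thm1}
Let $n\ge3$ and $K>1$.
\begin{enumerate}[{\upshape (i)}]
\item Suppose that $0<p<p_-$ and that $A$ satisfies {\upshape(A1)} and {\upshape(A2)} in $B_1$. Then for all $u\in W^{2,n}(B_1)$,
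$$
\|D^2u\|_{L^p(B_{1/2})}+\|Du\|_{L^{2p}(B_{1/2})}\le C\left(\|u\|_{L^\infty(B_1)}+\|Lu\|_{L^n(B_1)}\right),
$$
where $C=C(n,K,p)$.
\item Suppose that $p_+<2$ and $p\ge p_+$. Then \eqref{est} is false, even for smooth $A$ and smooth solutions of $Lu=0$. Moreover, there are $f\in L^\infty(B_1)$ and a matrix $A$ satisfying {\upshape(A1)} and {\upshape(A2)}, smooth away from the origin, with the following property. The problem \eqref{DP} in $B_1$ has exactly one solution $u\in C(\overline{B_1})\cap W^{2,1}_{loc}(B_1\setminus\{0\})$, and $D^2u\notin L^p(B_r\setminus\{0\})$ for every $0<r<1$.
\end{enumerate}
\end{thm}

Our second aim is to show that the two bounds meet. Whenever $p_-=p_+<2$, we write $p_*$ for the common value. In that case \emph{the estimate \eqref{est} holds if and only if $p<p_*$.}

\begin{thm}\label{thm2}
\begin{enumerate}[{\upshape (i)}]
\item Let $n=3$, $K>4$, and $r=K/2$. Then $p_-=p_+<2$, and $p_*$ is the only root in $(0,2)$ of
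\begin{equation}\label{eq3}
\frac{(2-p)(3-p)-2p(3-p)r-p(1-p)r^2+2(3-p)r^p-2pr^{p-1}}{1-p}=0,
\end{equation}
the left side being extended to $p=1$ by continuity.
\item There is an absolute constant $K_0$ such that $p_-=p_+<2$ for all $n\ge3$ and all $K\ge K_0$. For fixed $n$,
$$
p_*\sim 2n(n-1)^nK^{1-n}\qquad\text{as }K\to\infty.
$$
\item Let $\nu>1$ and $K=1+2\nu/\sqrt n$. As $n\to\infty$, both $p_-$ and $p_+$ converge to the only zero $p\in(0,2)$ of
$$
\Psi_p(\nu)=\int_0^\infty\left(1-e^{-s^2/2}\cosh\nu s\right)s^{-p-1}\,ds.
$$
\end{enumerate}
\end{thm}

In dimension three this settles when \eqref{DP} is solvable in the strong sense. Let $K_1=5.346\ldots$ be the only root greater than $4$ of
$$
(K+2)(K-10)+8(K-1)\ln(K/2)=0.
$$

\begin{corollary}\label{cor}
Let $n=3$.
\begin{enumerate}[{\upshape (i)}]
\item If $K<K_1$, there is $p>1$ with the following property. For every bounded $C^{1,1}$-domain $\om$, every $A$ satisfying {\upshape(A1)} and {\upshape(A2)}, and every $f\in L^3(\om)$, the problem \eqref{DP} has a solution in $C(\overline\om)\cap W^{2,p}_{loc}(\om)$.
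\item If $K\ge K_1$, there are $A$ satisfying {\upshape(A1)} and {\upshape(A2)} and $f\in L^\infty(B_1)$ for which \eqref{DP} has no solution in $C(\overline{B_1})\cap W^{2,1}_{loc}(B_1)$.
\end{enumerate}
\end{corollary}

\begin{rmk}
For $n=3$, equation \eqref{eq3} gives $p_*>1/2$ when $4<K\le7.5$. Hence the interior $W^{1,1}$-estimate, which fails for $K=2^{81}$ by \cite{LST}, is true for $K\le7.5$. In Theorem \ref{thm2} (iii), $\nu=1$ is the asymptotic Cordes threshold. Expanding $\cosh\nu s$ shows that $\Psi_p(\nu)$ is a multiple of the confluent hypergeometric function $M(-p/2,1/2,\nu^2/2)$, whose zeros occur in Davis's sharp inequalities for Brownian stopping times \cite{Da}.
\end{rmk}

\begin{rmk}
Several questions are left open. For $n\ge4$ and $K<K_0$, we do not claim that $p_-$ and $p_+$ always agree. We do not treat exponents above $2$, which occur in the Cordes range. We also claim neither that the gradient exponent $2p_*$ is optimal nor that the solution in Corollary \ref{cor} (i) is unique.
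\end{rmk}

Part (i) of Theorem \ref{thm1} is proved by sliding paraboloids of every opening onto the graph of $u$, a method used in \cite{Sav,Mo}. We slide them from below and from above and add the two area inequalities. The first order terms then cancel, which makes exponents up to $2$ accessible. The quasiconvexity of the truncated determinant is due to \v{S}ver\'ak \cite{Sv}, and Guerra \cite{Gu} has recently derived sharp inequalities for planar Hessians from quasiconvexity on symmetric matrices. Part (ii) uses an extremal function in the manner of Burkholder \cite{Bu}, and its splittings are infinitesimal relatives of the staircase laminates in \cite{AFS}. The two parts match because $G_p$ solves with equality the differential inequalities satisfied by the extremal function.

Section 2 collects the algebraic properties of $G_p$, and Section 3 contains the estimates on contact sets. Theorem \ref{thm1} is proved in Section 4. Theorem \ref{thm2} and Corollary \ref{cor} are proved in Section 5.

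\section{Preliminaries}

We write $|X|$ for the operator norm of a symmetric matrix $X$. The sums of the positive parts and of the negative parts of its eigenvalues are denoted by $\Sigma^+(X)$ and $\Sigma^-(X)$.

\subsection{The cone of admissible Hessians}

Define
$$
\cH=\{X:\Sigma^+\le K\Sigma^-,\ \Sigma^-\le K\Sigma^+\},\qquad
\cH^\circ=\{X:\Sigma^+<K\Sigma^-,\ \Sigma^-<K\Sigma^+\},
$$
and let $X_*=\operatorname{diag}(-1,0,\dots,0,1)\in\cH^\circ$.

\begin{lem}\label{select}
If $I\le A\le KI$ and $\tr(AX)=0$, then $X\in\cH$. Conversely, there is a smooth map $\mathbf a$ from $\cH^\circ$ to the symmetric matrices such that
$$
I\le\mathbf a(X)\le KI,\qquad\tr(\mathbf a(X)X)=0,\qquad\mathbf a(X_*)=\tfrac{K+1}2I.
$$
\end{lem}

\begin{proof}
As $A$ runs through $I\le A\le KI$, the number $\tr(AX)$ fills the interval $[\Sigma^+-K\Sigma^-,K\Sigma^+-\Sigma^-]$. This gives the first assertion. It also shows that for each $Z\in\cH^\circ$ there is $A_Z$ with $I<A_Z<KI$ and $\tr(A_ZZ)=0$. For $X$ near $Z$, the matrix $A_Z-\tr(A_ZX)X/\tr(X^2)$ has the first two required properties. These properties are preserved by convex combinations, so we may glue by a partition of unity. Near $X_*$ we use only the choice $A_{X_*}=\frac{K+1}2I$.
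\end{proof}

\subsection{The functions $G_p$}

Let $X$ have eigenvalues of both signs. Then $\phi(sX)=2$ for large $s$, and $\phi(sX)=O(s^2)$ as $s\to0$. Thus \eqref{defG} converges, and $G_p(X)$ is continuous in $(p,X)$. Clearly $G_p$ is even and homogeneous of degree $p$, and $G_p(0)=0$.

\begin{lem}\label{positive}
Let $0<p<2$. If $G_p(X_j)>0$ for $1\le j\le n-1$, then there is $c>0$ such that $G_p(X)\ge c|X|^p$ for all $X\in\cH$.
\end{lem}

\begin{proof}
By compactness, it is enough to prove $G_p(X)>0$ for $X\in\cH\setminus\{0\}$. Such an $X$ has a negative and a positive eigenvalue. Keep these fixed and vary a third eigenvalue. The values for which the matrix stays in $\cH$ form a compact interval. At its ends, $\Sigma^+=K\Sigma^-$ or $\Sigma^-=K\Sigma^+$. Since $P$ is convex in each single eigenvalue, $G_p$ is concave on this interval. As $G_p$ is even, we may therefore assume that $\Sigma^+(X)=K\Sigma^-(X)$.

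Let $j$ be the number of negative eigenvalues. Replace them by their mean, and do the same with the other $n-j$ eigenvalues. The result is a positive multiple of $X_j$. By the arithmetic-geometric mean inequality, this operation does not decrease $P(\pm sX)$. Hence it does not increase $G_p$.
\end{proof}

For $1\le i\le n-1$ and $a,z>0$, let $X_i(a,z)$ be the diagonal matrix with $i$ entries $-a$ and $n-i$ entries $z$. In particular $X_j=X_j(1,r_j)$. We set $g_i(a,z)=G_p(X_i(a,z))$.

\begin{lem}\label{identities}
Let $0<p<2$.
\begin{enumerate}[{\upshape (i)}]
\item If $(1-s)^i(1+rs)^{n-i}=\sum_{k=0}^nc_ks^k$, then
\begin{equation}\label{formula}
g_i(1,r)=\sum_{k=0}^nc_k\,\frac{1+(-1)^kr^{p-k}}{p-k}.
\end{equation}
For $p=1$, the term $k=1$ is to be read as $-c_1\ln r$.
\item We have
$$
\partial_zg_i=(n-i)\frac{g_i-g_{i+1}}{a+z}\quad(i\le n-2),\qquad
\partial_ag_i=i\,\frac{g_i-g_{i-1}}{a+z}\quad(i\ge2).
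$$
\item If $i=\lfloor n/2\rfloor$, then $g_i(1,1)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $X=X_i(1,r)$, the function $P(sX)$ equals $\sum c_ks^k$ on $[0,1]$ and vanishes for $s>1$. Likewise $P(-sX)$ equals $\sum c_k(-s)^k$ on $[0,1/r]$ and vanishes for $s>1/r$. Integrate over $(\epsilon,\infty)$ and let $\epsilon\to0$. The two terms containing $\epsilon^{1-p}$ cancel.

(ii) For fixed $s$, each of the sequences $(1-as)_+^i(1+zs)^{n-i}$ and $(1+as)^i(1-zs)_+^{n-i}$ satisfies the first identity, by direct differentiation. Here we use $i\ge1$ and $n-i-1\ge1$. We may differentiate under the integral in \eqref{defG}, since the derivative of $\phi(sX_i(a,z))$ is $O(s^2)$ and vanishes for large $s$. The second identity follows from $g_i(a,z)=g_{n-i}(z,a)$.

(iii) For either parity of $n$, we have $\phi(sX_i(1,1))=2-2(1-s^2)_+^i>0$.
\end{proof}

\section{Estimates on contact sets}

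In this section $A$ satisfies (A1) and (A2) in $B_1$, $u\in C^2(\overline{B_1})$, $f=Lu$, and
\begin{equation}\label{normal}
\|u\|_{L^\infty(B_1)}+\|f\|_{L^n(B_1)}\le1.
\end{equation}
We split the Hessian as
$$
D^2u=Y+gI,\qquad g=-f/\tr A.
$$
Then $|g|\le|f|$ and $\tr(AY)=0$, so that $Y\in\cH$ by Lemma \ref{select}.

For $t>0$, let $\Gamma_t^\pm$ be the set of all $x\in B_1$ such that
$$
\pm\left[u(y)-u(x)-Du(x)\cdot(y-x)\right]\ge-\frac t2|y-x|^2\quad\text{for all }y\in B_1,
$$
and let $\chi_t^\pm$ be its characteristic function. These sets increase with $t$, and $\pm D^2u\ge-tI$ on $\Gamma_t^\pm$. The function
$$
\Theta(x)=\min\{t\ge1:x\in\Gamma_t^+\cap\Gamma_t^-\}
$$
is bounded, because $u\in C^2(\overline{B_1})$. It satisfies $|D^2u|\le\Theta$.

Fix $1/2\le\sigma<R<1$. Choose $\eta\in C_c^\infty(B_{(\sigma+R)/2})$ with $0\le\eta\le1$ and $\eta=1$ on $B_\sigma$. Choose $t_0\ge1$ so that $2t_0^{-1/2}<\min\{(R-\sigma)/2,1-R\}$. The constants below may depend on $n,K,p,\sigma,R$, but not on $u$ or $A$. Taking $y=x\pm t^{-1/2}Du(x)/|Du(x)|$ in the definition of $\Gamma_t^\pm$, we find
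\begin{equation}\label{grad}
|Du|\le3t^{1/2}\ \text{ on }B_R\cap\Gamma_t^\pm\ \text{ for }t\ge t_0,\qquad\text{and so}\qquad|Du|\le C\Theta^{1/2}\ \text{ on }B_R.
\end{equation}

\begin{lem}\label{fixedt}
Let $\Phi_t=2-\chi_t^+P(Y/t)-\chi_t^-P(-Y/t)$. Then for all $t\ge t_0$,
$$
\int\eta\,\Phi_t\,dx\le\frac C{t^2}\int_{B_R}\left(\min\{t,\Theta\}^{3/2}+|f|^n\right)dx.
$$
\end{lem}

\begin{proof}
Let $y\in\operatorname{supp}\eta$. By \eqref{normal}, the function $\pm u(x)+\frac t2|x-y|^2$ attains its minimum over $\overline{B_1}$ at a point $x$ with $|x-y|\le2t^{-1/2}$. Hence $x\in B_R\cap\Gamma_t^\pm$ and $y=x\pm Du(x)/t$. By the area formula,
$$
\int\eta\,dy\le\int_{B_R}\chi_t^\pm\,\eta(x\pm Du/t)\,P(\pm D^2u/t)\,dx.
$$
Adding these two inequalities, we obtain $\int\eta\Phi_t\,dx\le\int_{B_R}E_t\,dx$, where
$$
E_t=\sum_\pm\chi_t^\pm\left[\eta(x\pm Du/t)P(\pm D^2u/t)-\eta(x)P(\pm Y/t)\right].
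$$
It remains to show that on $B_R$,
\begin{equation}\label{error}
|E_t|\le Ct^{-2}\left(\min\{t,\Theta\}^{3/2}+|g|^n\right).
\end{equation}

Suppose first that $t\le2\Theta(x)$. If $x\in\Gamma_t^\pm$, then $\pm Y\ge-(t+|g|)I$. Since $Y\in\cH$, this gives $|Y|+|D^2u|\le C(t+|g|)$. Using \eqref{grad}, we get
$$
|E_t|\le Ct^{-1/2}\left(1+\frac{|g|}t\right)^n+C\left(1+\frac{|g|}t\right)^{n-1}\frac{|g|}t
\le C\left(t^{-1/2}+\frac{|g|}t+\frac{|g|^n}{t^n}\right).
$$
Moreover $|g|/t\le t^{-1/2}(1+|g|^nt^{-n/2})\le t^{-1/2}+|g|^nt^{-2}$, because $n\ge3$. So \eqref{error} holds.

Suppose next that $t>2\Theta(x)$. Then $\chi_t^+=\chi_t^-=1$. Also $|g|\le|D^2u|\le\Theta$, so $|Y|\le2\Theta<t$. Therefore $E_t=H(Du/t,D^2u/t)-H(0,Y/t)$, where
$$
H(h,Z)=\eta(x+h)\det(I+Z)+\eta(x-h)\det(I-Z).
$$
The function $H$ is smooth and even. Hence $|DH(h,Z)|\le C(|h|+|Z|)$ on bounded sets, uniformly in $x$. By \eqref{grad},
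$$
|E_t|\le C\,\frac\Theta t\cdot\frac{\Theta^{1/2}+|g|}t.
$$
Since $|g|\le\Theta^{1/2}(1+|g|^n\Theta^{-n/2})\le\Theta^{1/2}+|g|^n/\Theta$, we obtain \eqref{error} again.
\end{proof}

\begin{lem}\label{boot}
If $0<p<p_-$, then
$$
\int_{B_\sigma}\Theta^p\,dx\le C+C\int_{B_R}\Theta^{(p-1/4)_+}\,dx.
$$
\end{lem}

\begin{proof}
Multiply the inequality of Lemma \ref{fixedt} by $t^{p-1}$ and integrate over $(t_0,\infty)$. Fubini's theorem applies, since $\Theta$ and $Y$ are bounded, so that $\Phi_t=O(t^{-2})$ uniformly in $x$. As $p<2$ and
$$
\int_1^\infty\min\{t,\Theta\}^{3/2}t^{p-3}\,dt\le\int_1^\infty\min\{t,\Theta\}^{7/4-\epsilon_p}t^{p-3}\,dt\le C\Theta^{(p-1/4)_+},
$$
where $\epsilon_p=0$ for $p>1/4$ and $\epsilon_p=1/4$ otherwise, the right side is at most $C+C\int_{B_R}\Theta^{(p-1/4)_+}dx$.

On the left side we write
$$
\Phi_t=\phi(Y/t)+\sum_\pm(1-\chi_t^\pm)P(\pm Y/t).
$$
Since $\phi\le2$, Lemma \ref{positive} gives
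$$
\int_{t_0}^\infty\phi(Y/t)\,t^{p-1}\,dt\ge G_p(Y)-\frac{2t_0^p}p\ge c|Y|^p-C.
$$
The remaining sum is nonnegative. If $\max\{t_0,2|Y|\}<t<\Theta$, then one of $\chi_t^\pm$ vanishes and the sum is at least $2^{-n}$. Consequently
$$
\int_{t_0}^\infty\Phi_t\,t^{p-1}\,dt\ge c|Y|^p-C+\frac{2^{-n}}p\left(\Theta^p-t_0^p-2^p|Y|^p\right)_+\ge c'\Theta^p-C
$$
with $c'>0$, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\begin{proof}[Proof of Theorem \ref{thm1} {\upshape(i)}]
By density and linearity, we may assume that $u\in C^2(\overline{B_1})$ and that \eqref{normal} holds. Apply Lemma \ref{boot} with the exponents $p,\,p-\frac14,\,p-\frac12,\dots$ on an increasing sequence of balls. After at most eight steps the exponent on the right is $0$. Hence $\int_{B_{1/2}}\Theta^p\,dx\le C$. The theorem follows from $|D^2u|\le\Theta$ and \eqref{grad}.
\end{proof}

For Part (ii), fix $0<p<2$ and let $Q=(0,1)^n$. Let $\cD$ be the set of diagonal matrices in $\cH^\circ$, regarded as an open cone in $\rn$. For $X\in\cD$ we define
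$$
V(X)=\sup\left\{\int_Q|X+D^2\vp|^p\,dx:\ \vp\in C_c^\infty(Q),\ X+D^2\vp\in\cH^\circ\text{ in }Q\right\}.
$$
Then $|X|^p\le V(X)\le\infty$. Also $V$ is homogeneous of degree $p$ and invariant under permutations of the entries. By scaling, $Q$ may be replaced by any cube parallel to it if the integral is replaced by the mean value.

\begin{lem}\label{concave}
The function $V$ is concave in each entry separately. If $V(X_*)<\infty$, then $V$ is finite and locally Lipschitz on $\cD$.
\end{lem}

\begin{proof}
Let $X,X'\in\cD$ differ only in the $i$th entry, and let $Z=\theta X+(1-\theta)X'$ with $0<\theta<1$. The segment $[X,X']$ lies in $\cD$, because $\Sigma^+-K\Sigma^-$ and $K\Sigma^+-\Sigma^-$ increase with each entry.

Given $\epsilon>0$, choose a smooth $1$-periodic function $h$ such that $Z+h''e_i\otimes e_i$ stays on this segment, equals $X$ on an interval of length $\theta-\epsilon$, and equals $X'$ on an interval of length $1-\theta-\epsilon$. This can be done by mollifying a step function of mean zero and integrating twice. Let $\zeta\in C_c^\infty(Q)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on a cube of volume $1-\epsilon$. For $\vp_k=k^{-2}\zeta(x)h(kx_i)$, the matrix $Z+D^2\vp_k$ is within $O(1/k)$ of the segment. So it lies in $\cH^\circ$ for large $k$. It equals $X$ and $X'$ on open sets of measure at least $\theta-C\epsilon$ and $1-\theta-C\epsilon$, respectively. Almost fill these sets with finitely many disjoint cubes, and add in each cube a rescaled competitor for $V(X)$ or $V(X')$. Letting $\epsilon\to0$, we get $V(Z)\ge\theta V(X)+(1-\theta)V(X')$.

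Since $V\ge0$, finiteness of $V$ at $Z$ implies finiteness at $X$ and $X'$. Hence, on any open box contained in $\cD$, either $V$ is identically infinite or it is finite and locally bounded. The set $\cD$ is connected. Indeed, multiplying the positive entries by a common factor moves any point within $\cD$ to the punctured hyperplane $\{\tr X=0\}\setminus\{0\}$, which is connected for $n\ge3$. Finally, locally bounded separately concave functions are locally Lipschitz.
\end{proof}

\begin{lem}\label{infinite}
Suppose that $\frac n{K+1}<j<\frac n2$ and $G_p(X_j)\le0$. Then $V(X_*)=\infty$.
\end{lem}

\begin{proof}
Assume that $V(X_*)<\infty$. Put $\rho=r_j$; the first hypothesis on $j$ says that $\rho>1$. Throughout the proof,
\begin{equation}\label{states}
j\le i\le n-j\qquad\text{and}\qquad\rho^{-1}<z/a<\rho.
\end{equation}
For such $(i,a,z)$, the ratio $(n-i)z/(ia)$ lies strictly between $K^{-1}$ and $K$. So $X_i(a,z)\in\cD$, and we may set $v_i(a,z)=V(X_i(a,z))$.

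Let $i<n-j$. Raise the $n-i$ entries equal to $z$ to the value $z+\delta$, one at a time. By concavity, each step increases $V$ by at most $\delta$ times the slope of the chord between the values $-a$ and $z$ of that entry. By Lemma \ref{concave}, this slope is $(v_i-v_{i+1})/(a+z)+O(\delta)$. The same argument applies to the entries $-a$ when $i>j$. Therefore the functions $w_i=v_i$ satisfy, almost everywhere,
\begin{align}
\partial_zw_i&\le(n-i)\frac{w_i-w_{i+1}}{a+z}&&(j\le i<n-j),\label{top}\\
\partial_aw_i&\le i\,\frac{w_i-w_{i-1}}{a+z}&&(j<i\le n-j).\label{bottom}
\end{align}

Let $\kappa$ be the supremum of $g_i/v_i$ over the set \eqref{states}. It is finite, since $g_i(1,z)$ is bounded and $v_i(1,z)\ge1$. It is positive by Lemma \ref{identities} (iii). From now on let
$$
w_i=\kappa v_i-g_i\ge0.
$$
These functions are homogeneous of degree $p$. They satisfy \eqref{top} and \eqref{bottom} by Lemma \ref{identities} (ii). We claim that $w_i(1,z)$ has a positive lower bound on the set \eqref{states}.

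By \eqref{top} and $w_{j+1}\ge0$, the function $(1+z)^{j-n}w_j(1,z)$ is nonincreasing. Since $g_j(1,\rho)=G_p(X_j)\le0$, we have $\liminf_{z\uparrow\rho}w_j(1,z)\ge\kappa$. Hence $w_j(1,z)\ge\kappa(1+\rho)^{-n}$. In the same way, \eqref{bottom} and $g_{n-j}(\rho,1)=G_p(X_j)\le0$ give $w_{n-j}(a,1)\ge\kappa(1+\rho)^{-n}$. By homogeneity, the claim holds for $i=j$ and $i=n-j$.

For $j<i<n-j$, both inequalities are available, and Euler's identity gives
$$
0\le pw_i=z\partial_zw_i+a\partial_aw_i\le nw_i-\frac{ia}{a+z}\,w_{i-1}.
$$
Thus $w_i\ge w_{i-1}/(n(1+\rho))$, and the claim follows by induction on $i$.

As $g_i(1,z)$ is bounded, the claim yields $\epsilon>0$ with $w_i\ge\epsilon g_i$ on the set \eqref{states}. Then $g_i/v_i\le\kappa/(1+\epsilon)$, contrary to the definition of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} {\upshape(ii)}]
By H\"older's inequality it suffices to take $p=p_+$. Then $V(X_*)=\infty$ by Lemma \ref{infinite}. Repeating a competitor periodically on a fine grid preserves the distribution of its Hessian and makes its $C^1$-norm small. So for every cube $Q'$ parallel to $Q$ and all $N,\epsilon>0$, there is $\vp\in C_c^\infty(Q')$ with
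\begin{equation}\label{block}
X_*+D^2\vp\in\cH^\circ,\qquad\|\vp\|_{C^1}\le\epsilon,\qquad\int_{Q'}|X_*+D^2\vp|^p\,dx\ge N.
\end{equation}
Take $Q'\subset B_{1/2}$, $u=\frac12X_*x\cdot x+\vp$, and $A=\mathbf a(D^2u)$, with $\mathbf a$ from Lemma \ref{select}. Then $A$ is smooth and $Lu=0$. Letting $N\to\infty$ with $\epsilon=1$ disproves \eqref{est}.

For the second assertion, choose cubes $Q_k$ in the shells $S_k=\{8^{-k}<|x|<2\cdot8^{-k}\}$, $k\ge1$. Choose $\vp_k\in C_c^\infty(Q_k)$ satisfying \eqref{block} with $N=1$ and $\epsilon=2^{-k}$. Put $u=\sum_k\vp_k$ and, away from the origin,
$$
A=\mathbf a(X_*+D^2u),\qquad f=\tr(AX_*).
$$
Then $u\in C^1(\overline{B_1})$ is smooth away from the origin and solves \eqref{DP}. The function $f$ is bounded, and $\int_{B_r\setminus\{0\}}|D^2u|^p\,dx=\infty$ for every $r$.

Let $w$ be the difference of two solutions in $C(\overline{B_1})\cap W^{2,1}_{loc}(B_1\setminus\{0\})$. Since $A$ is smooth away from the origin, so is $w$. To show that $w=0$, we use the barrier
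$$
\psi(x)=\int_{|x|}^1m(t)\,t^{1-n}\,dt.
$$
Here $m$ is the continuous function that equals $1$ on $[1/4,1]$, is a multiple of $t^{n-1}$ on each interval $[8^{-k},2\cdot8^{-k}]$, and is constant between these intervals. Then $\psi\in C^{1,1}_{loc}(\overline{B_1}\setminus\{0\})$. Outside the shells, $\psi$ is harmonic and $A=\frac{K+1}2I$. In each shell, $\psi$ has the form $c-c'|x|$ with $c'>0$, so $D^2\psi\le0$. Thus $L\psi\ge0$ almost everywhere.

On $[8^{-k}/4,8^{-k}]$ we have $m=2^{-(n-1)k}$, so this interval contributes at least $c\,2^{(2n-5)k}$ to $\psi$. Hence $\psi(x)\to\infty$ as $x\to0$. The Aleksandrov maximum principle \cite[Theorem 9.1]{GT} on $B_1\setminus\overline{B_\delta}$, with $\delta\to0$, gives $|w|\le\epsilon\psi$ for every $\epsilon>0$. So $w=0$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2} {\upshape(i)}]
Let $U_p(r)=g_1(1,r)$. Since $G_p$ is even,
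$$
G_p(X_1)=U_p(K/2),\qquad G_p(X_2)=(2K)^p\,U_p\big(1/(2K)\big),
$$
and $p_+=p_1$. Formula \eqref{formula} shows that $p(2-p)(3-p)U_p(r)$ is the left side of \eqref{eq3}. In particular $U_p(1)=\frac4{p(2-p)}$ and $U_p'(1)=0$. Differentiating twice, we obtain
\begin{equation}\label{U}
U_p(r)=\frac4{p(2-p)}\left(1-p\int_1^r(r-t)\,\omega_p(t)\,dt\right),
\end{equation}
where
$$
\omega_p(t)=\frac1{2(3-p)}+\frac12\,t^{p-2}+\frac{2-p}{2(3-p)}\,t^{p-3}
=\frac12\left(t^{p-2}+t^{p-3}+\int_1^t\tau^{p-4}\,d\tau\right).
$$
For $t>1$, the second expression increases with $p$. So for $r>1$, the bracket in \eqref{U} decreases strictly from $1$ to $1-(r-1)^2$ as $p$ goes from $0$ to $2$. For $r=K/2>2$ it has exactly one zero, which is $p_1$.

It remains to prove $p_2\ge p_1$. Let $R_p=p^{1/(p-1)}$, with $R_1=e$, and note that $R_p\ge2$. The first expression for $\omega_p$ is a convex combination of powers of $t$ with mean exponent $p-2$. Hence $\omega_p(t)\ge t^{p-2}$, and the bracket in \eqref{U} is at most $r(p-r^{p-1})/(p-1)$. Consequently
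\begin{equation}\label{large}
U_p(r)\le0\qquad\text{for }r\ge R_p.
\end{equation}
We claim that
\begin{equation}\label{small}
U_p(r)>0\qquad\text{for }\frac1{4R_p}\le r\le1.
\end{equation}
If $p<p_1$, then \eqref{large} gives $K/2<R_p$, and \eqref{small} gives $G_p(X_2)>0$. So the claim implies $p_2\ge p_1$.

By \eqref{U}, $U_p$ increases on $(0,1]$, so it suffices to consider $z=1/(4R_p)$. Put $q=1-p$ and $E=(4^q-1)/q$. The function $E$ is convex in $q$, with values $3/4$, $\ln4$, $3$ at $q=-1,0,1$. Since $z^{p-1}=4^q/p$, the left side of \eqref{eq3} at $r=z$ equals
$$
J=3+q-2E+2(2+q)\,\frac zp\,(E+2-q)-pz^2,
$$
and $pz^2\le1/32$. If $-1<q\le0$, the concave function $3+q-2E$ is at least $3-2\ln4>0.2$, so $J>0$. If $0<q<1$, then $p\ln p\ge-q$ gives $z/p=\frac14p^{p/q}\ge\frac1{4e}>0.09$. Also $E\le1.39+1.61q$ by convexity. Therefore
\begin{align*}
J&\ge3+q+0.18(4-q^2)-(1.64-0.18q)(1.39+1.61q)-\tfrac1{32}\\
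&\ge1.4-1.4q+0.1q^2>0.
\end{align*}
This proves \eqref{small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} {\upshape(ii)}]
Let $K\ge4$, $\ell=\ln(2nK)$, and $\theta=j/n$. The function $P(sX_j)=(1-s)_+^j(1+r_js)^{n-j}$ is log-concave on $[0,1)$. It attains its maximum at $s_*=(1-\theta)(K-1)/K$, and the maximum is
$$
M_j=\big(1+(K-1)\theta\big)^nK^{-j},\qquad1\le M_j\le K^{n-j}.
$$
Also $P(-sX_j)\le1$ for $s\ge0$ by the arithmetic-geometric mean inequality, since $\tr X_j>0$. We first show that
\begin{equation}\label{lower}
p_j\ge\frac1{9\ell M_j}\qquad\text{for all }j,
\end{equation}
and
\begin{equation}\label{upper}
p_j\le\frac{16n\ell}{M_j}\qquad\text{if }j\le\frac n2\text{ and }M_j\ge32n\ell^2.
\end{equation}

Let $s_0=1/(2nK)$. The absolute values of the eigenvalues of $X_j$ have sum at most $1/s_0$. Hence $\phi(sX_j)\ge2-2\cosh(s/s_0)\ge-2(s/s_0)^2$ for $s\le s_0$. Furthermore $\phi(sX_j)\ge-M_j$ for all $s$, and $\phi(sX_j)\ge1$ for $s\ge1$. For $p\le1/\ell$ we have $s_0^{-p}\le e$, and so
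$$
G_p(X_j)\ge\frac1p-e(2+M_j\ell)>\frac1p-9\ell M_j.
$$
This gives \eqref{lower}.

Now let $j\le n/2$, so that $s_*\ge1/(nK)$. Bernoulli's inequality gives $1-P(-sX_j)\le\min\{1,nKs\}$. The same bound holds for $1-P(sX_j)$ when $s\ge s_*$. For $0\le\tau\le1$, log-concavity gives $P(\tau s_*X_j)\ge M_j^\tau$. Therefore, if $p\le1/(2\ell)$,
$$
G_p(X_j)\le\frac{2(nK)^p}{p(1-p)}-\int_0^1(M_j^\tau-1)\,d\tau\le\frac8p+1-\frac{M_j-1}{n\ell}.
$$
The right side is negative for $p=16n\ell/M_j$ when $M_j\ge32n\ell^2$. This gives \eqref{upper}.

If $j\ge n/2$ or $j\le n/(K+1)$, then $M_j\le K^{n/2}$. The index $j_0=\lceil n/4\rceil$ satisfies $n/4\le j_0\le2n/5$. So it occurs in the definition of $p_+$, and $M_{j_0}\ge(K^{3/5}/4)^n$. There is an absolute constant $K_0$ such that
$$
\big(K^{1/10}/4\big)^n>144\,n\ln^2(2nK)\qquad\text{for all }n\ge3\text{ and }K\ge K_0.
$$
For such $K$, \eqref{lower} and \eqref{upper} show that $p_{j_0}<2$, and that $p_{j_0}<p_j$ for every $j$ excluded from the definition of $p_+$. Hence $p_-=p_+<2$.

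Finally, fix $n$ and let $K\to\infty$. For $j\ge2$, \eqref{lower} gives $p_j\ge K^{2-n}/(9\ell)$. For $j=1$ and $r=K/(n-1)$, the coefficients in \eqref{formula} are $c_n=-r^{n-1}$, $c_{n-1}=r^{n-1}+O(r^{n-2})$, and $c_k=O(r^{n-2})$ otherwise. With $p=\gamma r^{1-n}$, it follows that
$$
p\,G_p(X_1)\to2-\frac\gamma{n(n-1)}
$$
uniformly for bounded $\gamma>0$. Thus $p_*=p_1\sim2n(n-1)r^{1-n}$, as asserted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} {\upshape(iii)}]
The function $s^{-2}\ln\cosh\nu s$ decreases from $\nu^2/2$ to $0$. So $1-e^{-s^2/2}\cosh\nu s$ changes sign exactly once, from negative to positive, at some $s_1$. Hence $s_1^p\Psi_p(\nu)$ decreases strictly in $p$, from $+\infty$ to $-\infty$. Call its zero $p_\infty$.

Let $Z=X_j/(\tr X_j^2)^{1/2}$, $\tau=\tr Z$, and $\delta=|Z|\le1$. Then
$$
\tau^2=\frac{(K-1)^2}{1/j+K^2/(n-j)}\le\frac{n(K-1)^2}{(K+1)^2}\le\nu^2,\qquad
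\tau\delta=\frac{(K-1)\max\{1,r_j\}}{1+Kr_j}\le K-1.
$$
From $\ln(1+y)\le y-\frac{y^2}{2(1+|y|)}$ we get
\begin{equation}\label{gauss}
P(\pm sZ)\le\exp\left(\tau s-\frac{s^2}{2(1+\delta s)}\right).
\end{equation}
Let $n$ be so large that $K-1\le1/4$. Then \eqref{gauss} shows that $\phi(sZ)\ge0$ for $s\ge4\nu$ and that $\phi(sZ)$ is bounded. For $s\le1/2$ we have $\ln P(\pm sZ)=\pm\tau s+O(s^2)$. Hence $|\phi(sZ)|\le C(\nu)\min\{1,s^2\}$.

Consider indices $j=j(n)$ along a subsequence on which $\tau\to\tau_0$ and $\delta\to\delta_0$. If $\delta_0=0$, then
$$
\phi(sZ)\to2\left(1-e^{-s^2/2}\cosh\tau_0s\right)\ge2\left(1-e^{-s^2/2}\cosh\nu s\right).
$$
If $\delta_0>0$, then $\tau_0=0$, and \eqref{gauss} gives $\liminf\phi(sZ)>0$ for every $s>0$. In both cases, Fatou's lemma yields $\liminf G_{q_n}(Z)>0$ whenever $0<q_n\to q\in[0,p_\infty)$. Therefore $\liminf p_-\ge p_\infty$.

The index $j=\lceil n/2\rceil-1$ occurs in the definition of $p_+$ for large $n$, and for it $\tau\to\nu$ and $\delta\to0$. By dominated convergence, $G_p(Z)\to2\Psi_p(\nu)<0$ for $p_\infty<p<2$. Therefore $\limsup p_+\le p_\infty$.
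\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume $K>4$, since (A2) becomes weaker as $K$ increases. By \eqref{formula},
$$
8U_1(K/2)=(K+2)(10-K)-8(K-1)\ln(K/2).
$$
By \eqref{U} and the monotonicity noted after it, $p_*>1$ if and only if $K<K_1$. Part (ii) now follows from Theorem \ref{thm1} (ii) with $p=1$.

For Part (i), fix $1<p<p_*$. Extend $A$ by $I$ outside $\om$ and mollify it. This gives smooth matrices $A_k$ satisfying (A2) with $A_k\to A$ almost everywhere. Let $u_k\in W^{2,3}(\om)\cap W^{1,3}_0(\om)$ solve the corresponding problems \eqref{DP}; see \cite[Theorem 9.15]{GT}. By the Aleksandrov maximum principle and the global Krylov--Safonov estimate \cite[Theorem 9.1 and Corollary 9.29]{GT}, the functions $u_k$ are uniformly bounded and equicontinuous on $\overline\om$. By Theorem \ref{thm1} (i) and scaling, they are bounded in $W^{2,p}_{loc}(\om)$. A subsequence therefore converges uniformly, and weakly in $W^{2,p}_{loc}(\om)$, to a function $u$ vanishing on $\partial\om$. Since $A_k\to A$ in $L^{p/(p-1)}(\om)$, we conclude that $Lu=f$ almost everywhere.
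\end{proof}

\end{document}
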